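\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\BR}{\underline{\mathbf{R}}}
\newcommand{\mmt}[3]{\langle #1,#2,#3\rangle}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Var}{Var}
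\DeclareMathOperator{\val}{val}

\title{A $(2+c)n^2$ Lower Bound for the Border Rank\\ of Matrix Multiplication over Every Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, over every field, the border rank of $n\times n$ matrix multiplication is at least $(2+c)n^2$ for all sufficiently large $n$. The best previous bound was $2n^2-\lceil\log_2 n\rceil-1$, due to Landsberg and Micha{\l}ek, and no linear flattening can reach $2n^2$.

The proof imposes linear constraints on all three arguments of the tensor at once. After rescaling an approximate algorithm, we show that almost all constraints on the first argument can be absorbed by a small fraction of its rows and columns. An algorithm with about $2n^2$ products therefore yields three large subspaces whose product vanishes. A second-moment argument on the Boolean cube shows that no such subspaces exist.
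\end{abstract}

\section{Introduction}\label{sec:intro}

Write $\mmt nnn$ for the trilinear form $T(X,Y,Z)=\tr(XYZ)$ on $n\times n$ matrices over a field $\F$. Its \emph{rank} is the number of products in an optimal bilinear algorithm for matrix multiplication. Its \emph{border rank} $\BR_\F(\mmt nnn)$ is the corresponding number for approximate algorithms: the least $r$ for which there are linear forms $u_s,v_s,w_s$ with coefficients in $\F((\eps))$ such that
\begin{equation}\label{eq:approx}
  \sum_{s=1}^r u_s(X)\,v_s(Y)\,w_s(Z)=\tr(XYZ)+O(\eps).
\end{equation}
Over an algebraically closed field this is the least $r$ for which $T$ lies in the Zariski closure of the tensors of rank at most $r$~\cite[Chapter~20]{BCS}. Border rank determines the exponent of matrix multiplication just as rank does~\cite{Bini}, and the asymptotically fastest algorithms are built from approximate ones. Lower bounds for it are much harder to obtain, because the terms of \eqref{eq:approx} may diverge as $\eps\to0$.

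\subsection{Lower bounds for rank}

Bl\"aser~\cite{Blaser} proved that the rank of $\mmt nnn$ is at least $\frac52n^2-3n$ over every field. Shpilka~\cite{Shpilka} obtained $3n^2-o(n^2)$ over $\F_2$, and Landsberg~\cite{Landsberg} obtained the same bound over $\mathbb C$. For small formats, Wang~\cite{Wang} automated the substitution method over finite fields and showed that $\mmt333$ has rank at least $20$ over $\F_2$. Further work raised this to $21$~\cite{Wang21,Yang}, to $22$~\cite{RR}, and to the exact value $23$~\cite{Tomar}.

These proofs restrict an argument to a subspace on which many of the forms $u_s$ vanish, and they rely on controlling that subspace. For an approximate algorithm only the limit of the subspace is visible, and the control is lost.

\subsection{Lower bounds for border rank}

Over $\mathbb C$, Strassen~\cite{Strassen} proved $\BR(\mmt nnn)\ge\frac32n^2$, and Lickteig~\cite{Lickteig} added a linear term. Landsberg and Ottaviani~\cite{LO} reached $2n^2-n$ with Koszul flattenings. Landsberg and Micha{\l}ek~\cite{LM} combined these with a border version of substitution to get $2n^2-\lceil\log_2n\rceil-1$, and remarked that the known techniques appeared unable to reach $2n^2$. Border apolarity has since improved the bounds for small and for thin formats~\cite{CHL}.

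The constant $2$ is a barrier for linear flattenings. Sharpening~\cite{EGOW}, Lovitz~\cite{Lovitz} showed that they cannot certify border rank above $2N-1$ for any complex $N\times N\times N$ tensor. Border substitution passes this barrier for specially designed tensors~\cite{LMhay,Lovitz}. For matrix multiplication, however, the constraints it produces may delete whole rows of the first argument. Each deleted row gains $n$ products by substitution and loses $n$ in the flattening.

\subsection{Our contributions}

We improve the leading constant.

\begin{theorem}[Matrix multiplication]\label{thm:main}
There is an absolute constant $c>0$ such that, for every field $\F$ and all sufficiently large $n$,
\[
  \BR_\F(\mmt nnn)\ \ge\ (2+c)\,n^2 .
\]
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
lower bound for $\BR(\mmt nnn)$ & method & source\\
\midrule
$\frac32n^2$ & commutators & \cite{Strassen}\\[2pt]
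$\frac32n^2+\frac12n-1$ & commutators & \cite{Lickteig}\\[2pt]
$2n^2-n$ & Koszul flattenings & \cite{LO}\\[2pt]
$2n^2-\lceil\log_2n\rceil-1$ & flattenings and border substitution & \cite{LM}\\[2pt]
$(2+c)n^2$ & constraints on all three arguments & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Asymptotic lower bounds for the border rank of matrix multiplication.}
\label{tab:summary}
\end{table}

Table~\ref{tab:summary} compares the theorem with earlier bounds. The constant $c$ is effective but extremely small, and the theorem does not improve the known bounds for rank or for the exponent. It is incompatible with the estimate $\BR(\mmt{2^k}{2^k}{2^k})\le2^{2k+1}$ for all $k\ge5$ announced in the preprint~\cite{Sun}.

The proof uses no computation. It starts from the viewpoint of~\cite{Wang}, in which the terms of an algorithm impose constraints on an argument and the sandwich symmetry moves the resulting subspaces. Our constraints are those underlying the Koszul flattenings of~\cite{LO}. There are two new steps. First, we use the products $u_s(X)u_s(X')$ of the first argument \emph{with itself} to recover control of the limiting subspace. The rescaling needed for this is modeled on Langton's semistable reduction~\cite{Langton}. Second, we show that two Koszul kernels cannot be orthogonal in the way that a short algorithm would require.

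It remains open to obtain a substantial value of $c$. A natural target is $3n^2-o(n^2)$, the bound known for rank over $\mathbb C$.

Section~\ref{sec:toy} illustrates the method on Strassen's bound. Section~\ref{sec:framework} defines zero blocks and reduces Theorem~\ref{thm:main} to two propositions. Section~\ref{sec:stage1} constructs zero blocks from an algorithm, and Section~\ref{sec:stage2} rules them out.

\section{A toy example: \texorpdfstring{$\BR(\mmt nnn)\ge\frac32n^2$}{border rank at least 3n\^{}2/2}}\label{sec:toy}

Let $n$ be even, and take $X_1=I$ and matrices $X_2,X_3$ with invertible commutator. Given \eqref{eq:approx}, consider triples $y=(Y_{12},Y_{13},Y_{23})$ of matrices over $\F((\eps))$. The term $s$ provides a vector $\xi_s=(u_s(X_1),u_s(X_2),u_s(X_3))$ and a $2$-vector $v_s(y)$ in three variables. Require that the contraction of $v_s(y)$ with $\xi_s$ vanish. This is at most two linear constraints per term, so the solutions form a space of dimension at least $3n^2-2r$.

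The limit of this space as $\eps\to0$ has the same dimension. Multiplying the constraints by $w_s$ and summing shows that the limit satisfies
\[
  X_1Y_{13}+X_2Y_{23}=0,\qquad X_1Y_{12}-X_3Y_{23}=0,\qquad X_2Y_{12}+X_3Y_{13}=0 .
\]
These equations give $(X_2X_3-X_3X_2)Y_{23}=0$, and then $y=0$. Hence $r\ge\frac32n^2$.

Now use many matrices $X_1,\dots,X_t$ and multivectors of degree about $(1-p)t/2$, with $p$ small. The limiting equations have a solution space of relative dimension about $2p-2p^2$. If $r$ is close to $2n^2$, the constraints leave a subspace of relative dimension about $p$. This is no contradiction, but the subspace fills \emph{more than half} of the solution space. The same holds for the third argument. So the two subspaces cannot avoid each other by using different values of the index that $Y$ and $Z$ share.

Finally, impose the same constraints on multivectors of degree about $pt$ in the first argument. The three degrees add up to $t$, and three multivectors killed by the same contraction have zero product in degree $t$. The three subspaces are therefore orthogonal. We will show that this is impossible once the first one has relative codimension well below $p$. Counting constraints gives only about $2p$, and most of the work goes into closing that gap.

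\section{Subspaces and symmetries}\label{sec:framework}

Extending the field cannot increase border rank, so we assume that $\F$ is algebraically closed. Put $N=n^2$, and let $A,B,C$ be the three copies of $\F^{n\times n}$. Logarithms are natural from now on.

\subsection{Graded subspaces}

Let $\Lambda=\bigoplus_d\Lambda^d\F^t$, with basis $e_I$ for $I\subseteq[t]$. Let $\iota_l$ be contraction with the $l$-th coordinate, and put $\iota_\xi=\sum_l\xi_l\iota_l$. For $\xi\ne0$ the kernel of $\iota_\xi$ is the exterior algebra of the hyperplane $\xi^\perp$. It has codimension $\binom{t-1}{d-1}$ in degree $d$.

For a graded subspace $\cY=\bigoplus_d\cY^d$ of $\Lambda\otimes S$ and $0<\theta<1$, define its \emph{size}
\[
  |\cY|_\theta=\sum_d\theta^d(1-\theta)^{t-d}\dim\cY^d .
\]
Thus $|\Lambda\otimes S|_\theta=\dim S$ and $|\ker\iota_\xi|_\theta=1-\theta$. We write $\mu_\theta$ for the law of a random subset containing each element independently with probability $\theta$. Throughout, $0<p<1$ and
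\[
  \theta=(1-p)/2 .
\]

Extend $T$ to a trilinear form on $(\Lambda\otimes A)\times(\Lambda\otimes B)\times(\Lambda\otimes C)$ by
\[
  \langle\alpha\otimes X,\ \alpha'\otimes Y,\ \alpha''\otimes Z\rangle
  =(\text{coefficient of $e_{[t]}$ in }\alpha\wedge\alpha'\wedge\alpha'')\cdot\tr(XYZ).
\]
For a tuple $X=(X_1,\dots,X_t)\in A^t$, let $\ker_B(X)\subseteq\Lambda\otimes B$ and $\ker_C(X)\subseteq\Lambda\otimes C$ be the kernels of the Koszul maps
\[
  \alpha\otimes Y\mapsto\sum_l\iota_l\alpha\otimes X_lY,
  \qquad
  \alpha\otimes Z\mapsto\sum_l\iota_l\alpha\otimes ZX_l .
\]

\subsection{Zero blocks}

Suppose $6\mid n$. Let $P$ be a space of row vectors and $Q$ a space of column vectors, both of dimension $n/6$, and put
\[
  A_{P,Q}=\{X'\in A:\ PX'=0,\ X'Q=0\}.
\]
Call $(P,Q,X)$ \emph{admissible} if $X\in A^t$ and $PX_lQ=0$ for all $l$. An \emph{$(\eta,\sigma)$-zero block} for $(P,Q,X)$ is a triple of graded subspaces
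\[
  \cX\subseteq\Lambda\otimes A_{P,Q},\qquad \cY\subseteq\ker_B(X),\qquad \cZ\subseteq\ker_C(X)
\]
with $\langle\cX,\cY,\cZ\rangle=0$ and
\[
  |\cX|_p\ge\dim A_{P,Q}-\eta N,\qquad |\cY|_\theta\ge\sigma N,\qquad |\cZ|_\theta\ge\sigma N .
\]

We use three elementary facts.

\paragraph{Symmetry.} For $g,g'\in\GL_n$, the \emph{sandwich} map $(X,Y,Z)\mapsto(gXg',\,g'^{-1}Y,\,Zg^{-1})$ preserves $T$ and carries Koszul kernels to Koszul kernels. These maps act transitively on the pairs $(P,Q)$.

\paragraph{Closedness.} Graded subspaces with a given lower bound on their size form a projective variety, namely a finite union of products of Grassmannians. So if we impose closed conditions that depend polynomially on parameters, the set of parameters for which a solution exists is Zariski closed.

\paragraph{Initial subspaces.} Give integer weights to the basis vectors of three spaces, and suppose that a trilinear form is nonzero only on basis triples of one fixed total weight. The \emph{initial subspace} of a subspace is spanned by the lowest-weight components of its elements, and has the same dimension. If the form vanishes on three subspaces, it vanishes on their initial subspaces.

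\subsection{The two stages}

\begin{proposition}[Zero blocks from an algorithm]\label{prop:exist}
For every $0<\delta<1$ there are integers $t_0=O(\delta^{-7})$ and $n_0$ and a constant $C_\delta$ with the following property. Let $t\ge t_0$, let $n$ be a sufficiently large multiple of $n_0$, and suppose $r=\BR(\mmt nnn)\le3N$. Then every admissible triple has an $(\eta,\sigma)$-zero block with
\[
  \eta=\delta p+3t_0p^2,\qquad \sigma=1-\theta r/N-C_\delta/n .
\]
\end{proposition}

\begin{proposition}[A triple with no zero block]\label{prop:none}
There are absolute constants $c_0,p_0>0$ with the following property. For every $p<p_0$ there are arbitrarily large $t$ such that, for some $n_1$ and every multiple $n$ of $n_1$, some admissible triple has no $(\eta,\sigma)$-zero block with
\[
  \eta=\frac{c_0\,p}{\log(1/p)},\qquad \sigma=p-\frac{p^2}{2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
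Put $p=\delta^9$. For a sufficiently small absolute constant $\delta$ we have $p<p_0$ and
\[
  \delta p+3t_0p^2\le2\delta p\le c_0p/\log(1/p).
\]
Fix such a $\delta$, and fix $t\ge t_0$ and $n_1$ as in Proposition~\ref{prop:none}. Let $n$ be a large multiple of $n_0n_1$. If $r\le(2+p^2)N$, then
\[
  1-\theta r/N-C_\delta/n\ \ge\ p-p^2/2+p^3/2-C_\delta/n\ \ge\ p-p^2/2,
\]
and the two propositions contradict each other. So $r>(2+p^2)n^2$ for these $n$. Border rank is nondecreasing in $n$, so rounding $n$ down to a multiple of $n_0n_1$ gives the theorem with $c=p^2/2$.
\end{proof}

\section{From an algorithm to a zero block}\label{sec:stage1}

This section proves Proposition~\ref{prop:exist}. Fix the parameters
\[
  t_2=\lceil12000/\delta\rceil,\qquad t_1=t_2+972,\qquad \nu=\lceil108t_1/\delta\rceil,\qquad
  t_0=18\nu(\nu+1)^2t_1,\qquad n_0=90\nu ,
\]
so that $t_0=O(\delta^{-7})$. For a large multiple $n$ of $n_0$ put
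\[
  R=3N,\qquad m=n/18,\qquad \kappa_1=\lfloor\delta N/(4t_1t_2)\rfloor\ge3,\qquad \kappa_2=1000 .
\]
Note that $R/m^2=972$. Let $\KK=\F((\eps))$ and $\OO=\F[[\eps]]$, and write $A_\KK$ and $A_\OO$ for the matrices over these rings. Fix a decomposition \eqref{eq:approx} with $r\le R$. For a bilinear map $\beta$, we write $\beta(S_1,S_2)$ for the span of its values on $S_1\times S_2$.

\subsection{Rescaling the first argument}\label{sec:rescale}

We first put the forms $u_s$ in general position. For $R$ linear forms $u=(u_1,\dots,u_R)$ on $A$, let
\[
  \omega(u)=(u_1\otimes u_1)\wedge\dots\wedge(u_R\otimes u_R)\in\Lambda^R(A^*\otimes A^*).
\]
We use Kempf's theorem~\cite[Section~3]{Kempf}, together with the standard description of the null cone~\cite{MFK}, in the following form. Let a connected semisimple group act linearly on a vector space over an algebraically closed field. If all homogeneous invariants of positive degree vanish at a vector $v\ne0$, then the stabilizer of the line through $v$ lies in a proper parabolic subgroup.

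\begin{lemma}\label{lem:invariant}
There are forms $u^\circ$ over $\F$ and a homogeneous $\SL(A)\times\SL(A)$-invariant polynomial $f$ of positive degree with $f(\omega(u^\circ))\ne0$.
\end{lemma}

\begin{proof}
Split $A^*$ into $N/5$ summands of dimension $5$. In each, choose a basis $\phi_1,\dots,\phi_5$ and take the $15$ forms $\phi_i$ and $\phi_i+\phi_j$ for $i<j$. Their tensor squares are a basis of the symmetric tensors on that summand. So $\omega(u^\circ)\ne0$, and its line is fixed by the wreath product $\GL_5\wr S_{N/5}$ acting in the same way on both factors. We may scale the elements of this group to have determinant one. The group is irreducible on $A^*$, whereas a proper parabolic subgroup of $\SL(A)\times\SL(A)$ preserves a proper nonzero subspace of one factor. Kempf's theorem gives the claim.
\end{proof}

Set $u_s=0$ for $r<s\le R$, and replace $u$ by $u+\eps^Mu^\circ$. The polynomial $\lambda\mapsto f(\omega(u+\lambda u^\circ))$ is nonzero. So for a suitable large $M$, equation \eqref{eq:approx} still holds and $f(\omega(u))\ne0$. In particular, every $u_s$ is nonzero and the bilinear map
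\[
  \beta_\KK\colon A_\KK\times A_\KK\to\KK^R,\qquad \beta_\KK(x,x')=\bigl(u_s(x)u_s(x')\bigr)_{s\le R},
\]
spans $\KK^R$.

A \emph{lattice} $L$ is the $\OO$-span of a $\KK$-basis, and $\bar L=L/\eps L$. For lattices $L_1,L_2\subseteq A_\OO$, let $L_3\subseteq\KK^R$ be the lattice generated by the values of $\beta_\KK$ on $L_1\times L_2$. Reduction modulo $\eps$ gives a bilinear map and two linear maps over $\F$,
\[
  \beta\colon\bar L_1\times\bar L_2\to\bar L_3\cong\F^R,\qquad \pi_i\colon\bar L_i\to A_\OO/\eps A_\OO=A .
\]

\begin{lemma}[Rescaling]\label{lem:rescale}
The lattices $L_1,L_2$ can be chosen so that $\dim\ker\pi_i\le R/\kappa_i$ for $i=1,2$, and so that all subspaces $S_i\subseteq\bar L_i$ satisfy
\begin{equation}\label{eq:spread}
  \codim\beta(S_1,S_2)\le\kappa_1\codim S_1+\kappa_2\codim S_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell(L)$ be the valuation of the determinant of a basis of $L$. Consider the integer
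\[
  \Phi(L_1,L_2)=\kappa_1\ell(L_1)+\kappa_2\ell(L_2)-\ell(L_3).
\]
We claim that $\Phi$ is bounded below. Write $\beta_\KK$ as an $R\times N^2$ matrix, using bases $g_1,g_2\in\GL_N(\KK)$ of $L_1,L_2$. Its maximal minors are the coordinates $\omega'$ of $\omega(u)$ in these bases, and their least valuation is $\ell(L_3)$. If $f$ has degree $e$, then invariance and $R=3N$ give
\[
  f(\omega')=(\det g_1\det g_2)^{3e}f(\omega(u)).
\]
Hence $e\,\ell(L_3)\le3e(\ell(L_1)+\ell(L_2))+\val f(\omega(u))$. Since $\kappa_i\ge3$ and $\ell(L_i)\ge0$, the claim follows. Choose $L_1,L_2$ minimizing $\Phi$.

Replace each $L_i$ by the preimage of $S_i$. Then $\ell(L_i)$ grows by $\codim S_i$. The new $L_3$ lies in the preimage of $\beta(S_1,S_2)$, so $\ell(L_3)$ grows by at least $\codim\beta(S_1,S_2)$. Minimality gives \eqref{eq:spread}.

Alternatively, replace one $L_i$ by $\eps^{-1}L_i\cap A_\OO$. Then $\ell(L_i)$ drops by $\dim\ker\pi_i$. The new $L_3$ lies in $\eps^{-1}L_3$, so $\ell(L_3)$ drops by at most $R$. Minimality gives $\kappa_i\dim\ker\pi_i\le R$.
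\end{proof}

\subsection{Hooks}\label{sec:hooks}

Given $h$ column vectors $\mathbf u_a$ and $h$ row vectors $\mathbf v_b$, the span of all matrices $\mathbf u_a\mathbf v$ and $\mathbf u\mathbf v_b$, with $\mathbf u,\mathbf v$ arbitrary, is a \emph{hook of width $h$}. Hooks add, and so do their widths. After a sandwich map, a hook of width $h\le n$ lies in the space of matrices supported on the first $h$ rows and the first $h$ columns.

\begin{lemma}\label{lem:hook}
Let $\cE\subseteq\Hom(A,S)$ be a linear space, where $S$ is finite-dimensional. There are a hook $H$ of width $m$ and a subspace $\Xi\subseteq S$ with $\dim\Xi\le(\dim\cE)/m^2$ such that every $\phi\in\cE$ vanishing on $H$ has image in $\Xi$.
\end{lemma}

\begin{proof}
Take generic $\mathbf u_1,\dots,\mathbf u_m$ and $\mathbf v_1,\dots,\mathbf v_m$, and let $H$ be their hook. Let $\cE_{ab}$ consist of the maps in $\cE$ that vanish on $\mathbf u_{a'}\mathbf v$ and $\mathbf u\mathbf v_{b'}$ for all $a'<a$, $b'<b$ and all $\mathbf u,\mathbf v$. By genericity, $(\mathbf u,\mathbf v)=(\mathbf u_a,\mathbf v_b)$ maximizes $\dim\cE_{ab}(\mathbf u\mathbf v)$.

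Order the $m^2$ matrices $\mathbf u_a\mathbf v_b$ lexicographically. The maps in $\cE_{ab}$ vanish on all that precede $\mathbf u_a\mathbf v_b$, so $\sum_{a,b}\dim\cE_{ab}(\mathbf u_a\mathbf v_b)\le\dim\cE$. Choose $(a,b)$ for which $\Xi=\cE_{ab}(\mathbf u_a\mathbf v_b)$ has dimension at most $(\dim\cE)/m^2$.

Suppose that $\phi\in\cE$ vanishes on $H$ and $\phi(\mathbf u\mathbf v)\notin\Xi$ for some $\mathbf u,\mathbf v$. Put $M_\lambda=(\mathbf u_a+\lambda\mathbf u)(\mathbf v_b+\lambda\mathbf v)$. Then $\phi\in\cE_{ab}$ and $\phi(M_\lambda)=\lambda^2\phi(\mathbf u\mathbf v)$. Choose maps $\phi_i\in\cE_{ab}$ whose values at $M_0$ are a basis of $\Xi$. The vectors $\phi_i(M_\lambda)$ and $\phi(\mathbf u\mathbf v)$ are independent at $\lambda=0$, hence for generic $\lambda$. So $\dim\cE_{ab}(M_\lambda)>\dim\Xi$, contradicting maximality. Since rank-one matrices span $A$, the lemma follows.
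\end{proof}

The next lemma says that a bounded number of matrices from a hook, multiplied with that hook, already span almost everything.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $\beta\colon A\times A\to\F^R$ be bilinear and satisfy \eqref{eq:spread}. There are a hook $H$ of width $2m$ and matrices $a_1,\dots,a_{t_0}\in H$ with
\[
  \codim\sum_{l\le t_0}\beta(a_l,H)\le\delta N .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: bad tuples are rare.} For $x\in A^{t_2}$ let $M(x)\colon A^{t_2}\to\F^R$ send $x'$ to $\sum_l\beta(x_l,x'_l)$. Let $\cD$ be the closed set of those $x$ with $\codim\im M(x)>\delta N/2$. We claim that every component of $\cD$ has codimension greater than $t_1t_2$.

Suppose that some component has codimension at most $t_1t_2$, and let $x$ be a point of it where $M$ has maximal rank. Differentiating the vanishing minors, as in the theory of matrix spaces of bounded rank~\cite{Flanders}, gives
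\[
  M(\dot x)\ker M(x)\subseteq\im M(x)
\]
for each tangent vector $\dot x$ to the component at $x$. The kernel of $M(x)$ has codimension at most $R$. So for some $l$ its projection $S_2$ to the $l$-th coordinate has codimension at most $R/t_2$ in $A$. The tangent vectors supported on the $l$-th coordinate form a subspace $S_1\subseteq A$ of codimension at most $t_1t_2$. Then $\beta(S_1,S_2)\subseteq\im M(x)$, and \eqref{eq:spread} gives
\[
  \codim\im M(x)\le\kappa_1t_1t_2+\kappa_2R/t_2\le\delta N/2 .
\]
This contradicts $x\in\cD$.

\emph{Step 2: a hook in the second argument.} Consider pairs $(G,x)$, where $G$ is a $t_2\times t_1$ scalar matrix of rank $t_2$, $x\in A^{t_1}$, and $Gx\in\cD$. By Step~1 they form a variety of dimension less than $t_1N$. So we can fix $x\in A^{t_1}$ with $Gx\notin\cD$ for every such $G$.

Apply Lemma~\ref{lem:hook} to the space of maps
\[
  x'\mapsto\bigl(q(\beta(x_l,x'))\bigr)_{l\le t_1}\in\F^{t_1},\qquad q\in(\F^R)^* .
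\]
We obtain a hook $H_2$ of width $m$ and a subspace $\Xi\subseteq\F^{t_1}$ of dimension at most $972=t_1-t_2$. Choose $G$ of rank $t_2$ with $G\Xi=0$. Every $q$ that annihilates $\sum_l\beta(x_l,H_2)$ then annihilates $\im M(Gx)$. Hence
\begin{equation}\label{eq:step2}
  \codim\sum_{l\le t_1}\beta(x_l,H_2)\le\delta N/2 .
\end{equation}
With $H_2$ fixed this is an open condition, so it holds for generic $x\in A^{t_1}$.

\emph{Step 3: a hook in the first argument.} Put $n'=m/\nu$. Take generic matrices $U_0,\dots,U_\nu\in\F^{n\times n'}$ and $V_0,\dots,V_\nu\in\F^{n'\times n}$, and consider the $(\nu+1)^2$ subspaces $\beta(U_aV_b,H_2)$ of $\F^R$. Let $\Delta_{ab}$ be the amount by which the dimension of their sum drops when the subspace $(a,b)$ is omitted. The drops add up to at most $R$. By genericity they are unchanged by permuting the indices $a$ or the indices $b$, so they are all equal. Thus
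\begin{equation}\label{eq:drop}
  \Delta_{00}\le R/(\nu+1)^2 .
\end{equation}
All the products $U_aV_b$ other than $U_0V_0$ lie in the hook $H_1$ of width $m$ given by the columns of $U_1,\dots,U_\nu$ and the rows of $V_1,\dots,V_\nu$.

Every matrix is a sum of $18\nu=n/n'$ matrices of rank at most $n'$. Keep $U_1,\dots,U_\nu$ and $V_1,\dots,V_\nu$ fixed, and make $18\nu t_1$ independent generic choices of $(U_0,V_0)$. Summing the products $U_0V_0$ in groups of $18\nu$ gives a generic tuple $x\in A^{t_1}$, which satisfies \eqref{eq:step2}. Let $a_1,\dots,a_{t_0}$ list the products $U_aV_b$ with $(a,b)\ne(0,0)$ for all these choices, padded with zeros. They lie in $H_1$. By \eqref{eq:drop}, adding all the spaces $\beta(U_0V_0,H_2)$ to $\sum_l\beta(a_l,H_2)$ raises its dimension by at most
\[
  18\nu t_1R/(\nu+1)^2\le54t_1N/\nu\le\delta N/2 .
\]
The enlarged sum contains $\sum_l\beta(x_l,H_2)$. So $H=H_1+H_2$ has the required property.
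\end{proof}

\subsection{The constraints}\label{sec:constraints}

Take the lattices of Lemma~\ref{lem:rescale}. We identify each $\bar L_i$ with $A$, as follows.

The image of $\pi_1$ has a complement $E_1$ spanned by at most $R/\kappa_1\le C_\delta$ matrix units, where $C_\delta$ does not depend on $n$. The annihilator of $\im\pi_2$ has dimension at most $R/\kappa_2<m^2$. By Lemma~\ref{lem:hook} with $S=\F$, there is a hook $H_0$ of width $m$ on which no nonzero element of this annihilator vanishes. So $\im\pi_2$ has a complement $E_2\subseteq H_0$.

Choose an isomorphism $A\to\bar L_i$ that is a right inverse of $\pi_i$ on $\im\pi_i$ and maps $E_i$ onto $\ker\pi_i$. Under these identifications $\beta$ is a bilinear map $A\times A\to\F^R$ satisfying \eqref{eq:spread}, and $\pi_i$ is a projection of $A$ with kernel $E_i$. For $x\in A^t$ define
\[
  D_x\colon\Lambda\otimes A\to\Lambda\otimes\F^R,\qquad \alpha\otimes x'\mapsto\sum_l\iota_l\alpha\otimes\beta(x_l,x').
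\]
Put $\sigma=1-\theta r/N-C_\delta/n$.

\begin{lemma}[Constraints]\label{lem:constraints}
For every $x\in A^t$ there are graded subspaces $\cX'\subseteq\ker D_x$, $\cY\subseteq\ker_B(x)$ and $\cZ\subseteq\ker_C(x)$ with $\langle\pi_2\cX',\cY,\cZ\rangle=0$ and
\[
  |\cX'|_p\ge N-pR,\qquad |\cY|_\theta\ge\sigma N,\qquad|\cZ|_\theta\ge\sigma N .
\]
\end{lemma}

\begin{proof}
Lift $x$ to $\tilde x\in L_1^t$ so that each vector $\xi_s=(u_s(\tilde x_l))_{l\le t}$ is nonzero. This is possible because $u_s\ne0$. Extend $u_s,v_s,w_s$ to $\Lambda$-valued maps, and define graded subspaces over $\KK$ by
\begin{align*}
  \tilde\cX&=\{x'\in\Lambda\otimes A_\KK:\ \iota_{\xi_s}u_s(x')=0\text{ for }s\le R\},\\
  \tilde\cY&=\{y\in\Lambda\otimes B_\KK:\ \iota_{\xi_s}v_s(y)=0\text{ for }s\le r\},\\
  \tilde\cZ&=\{z\in\Lambda\otimes C_\KK:\ \iota_{\xi_s}w_s(z)=0\text{ for }s\le r\}.
\end{align*}
Counting constraints gives $|\tilde\cX|_p\ge N-pR$ and $|\tilde\cY|_\theta,|\tilde\cZ|_\theta\ge N-\theta r$. Intersect these spaces with $\Lambda\otimes L_2$, $\Lambda\otimes B_\OO$ and $\Lambda\otimes C_\OO$ respectively, and reduce modulo $\eps$. We obtain subspaces $\cX',\cY_0,\cZ_0$ over $\F$ with the same dimensions in each degree.

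The equations of $\tilde\cX$ say that $\sum_l(\iota_l\otimes\beta_\KK(\tilde x_l,\cdot))x'=0$. Reducing modulo $\eps L_3$ gives $\cX'\subseteq\ker D_x$.

For $x',y,z$ in the three spaces and $s\le r$, the multivectors $u_s(x')$, $v_s(y)$, $w_s(z)$ lie in the exterior algebra of the hyperplane $\xi_s^\perp$. So their product has no component of degree $t$. Summing over $s$ and using \eqref{eq:approx} gives $\langle\pi_2\cX',\cY_0,\cZ_0\rangle=0$.

For $y\in\tilde\cY$ and $Z\in C$ we have $\sum_{s\le r}w_s(Z)\,\iota_{\xi_s}v_s(y)=0$. By \eqref{eq:approx} this reduces to $\cY_0\subseteq\ker_B(\pi_1x)$. Likewise $\cZ_0\subseteq\ker_C(\pi_1x)$.

Finally, put $\cY=\cY_0\cap\ker_B(x)$ and $\cZ=\cZ_0\cap\ker_C(x)$. Each $x_l-\pi_1x_l$ lies in $E_1$, which is supported on at most $C_\delta$ rows and $C_\delta$ columns. So in degree $d$ each intersection loses at most $C_\delta n\binom{t}{d-1}$ dimensions. The loss of size is at most $C_\delta n\,\theta/(1-\theta)\le C_\delta n$.
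\end{proof}

\subsection{Degeneration}\label{sec:degeneration}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Let $H$ be a hook of width $3m=n/6$ containing $H_0$ and the hook of Lemma~\ref{lem:absorb}. Transport $\beta$ and $\pi_2$ by a sandwich map, which preserves the conclusion of Lemma~\ref{lem:constraints}. Enlarging $H$ if necessary, we may then assume that $H$ consists of all matrices supported on the first $n/6$ rows and the first $n/6$ columns.

Let $P$ and $Q$ be spanned by the first $n/6$ coordinate vectors, so that $A=H\oplus A_{P,Q}$. By symmetry it suffices to treat this pair. A tuple is admissible for it exactly when its matrices vanish on the upper left $(n/6)\times(n/6)$ corner.

Take a generic $a\in H^t$, so that $\sum_{l\le t_0}\beta(a_l,H)$ has codimension at most $\delta N$. Take any $x^\circ\in A^t$. Put
\[
  G_\lambda=\operatorname{diag}(\lambda I_{n/6},I_{5n/6}),\qquad
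  \rho_\lambda(X')=G_\lambda X'G_\lambda,\qquad
  X(\lambda)=\lambda^{-1}\rho_\lambda(a+\lambda x^\circ).
\]
Since $a\in H^t$, the tuple $X(\lambda)$ is polynomial in $\lambda$. Its value $X(0)$ is zero on the corner, equals $a$ on the rest of the hook, and equals $x^\circ$ outside the hook.

For $\lambda\ne0$, apply Lemma~\ref{lem:constraints} to $a+\lambda x^\circ$, and replace $\cY,\cZ$ by $G_\lambda^{-1}\cY$ and $\cZ G_\lambda^{-1}$. The resulting subspaces have the sizes stated in that lemma and satisfy
\[
  \cX'\subseteq\ker D_{a+\lambda x^\circ},\quad
  \cY\subseteq\ker_B(X(\lambda)),\quad
  \cZ\subseteq\ker_C(X(\lambda)),\quad
  \langle\rho_\lambda\pi_2\cX',\cY,\cZ\rangle=0 .
\]
By closedness such subspaces also exist for $\lambda=0$. The map $\rho_0$ is the projection onto $A_{P,Q}$ along $H$, and $\rho_0\pi_2=\rho_0$ because $E_2\subseteq H$. So $\cX=\rho_0\cX'$ satisfies $\langle\cX,\cY,\cZ\rangle=0$.

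It remains to bound the size of $\cX$. Let $\Lambda'$ be the exterior algebra on $e_{t_0+1},\dots,e_t$. For $\alpha\in\Lambda'$, $l\le t_0$ and $x'\in H$, the component of $D_a(e_l\wedge\alpha\otimes x')$ in $\Lambda'\otimes\F^R$ is $\alpha\otimes\beta(a_l,x')$. Hence $D_a$ has rank at least $(R-\delta N)\binom{t-t_0}{d-1}$ on $\Lambda^d\otimes H$. Since $\cX'\subseteq\ker D_a$,
\[
  |\cX'\cap(\Lambda\otimes H)|_p\ \le\ \dim H-(R-\delta N)\,p(1-p)^{t_0-1}
  \ \le\ \dim H-pR+(\delta p+3t_0p^2)N .
\]
Subtracting this from $|\cX'|_p\ge N-pR$ gives $|\cX|_p\ge\dim A_{P,Q}-\eta N$.

So $(P,Q,X(0))$ has an $(\eta,\sigma)$-zero block. As $a$ and $x^\circ$ vary, $X(0)$ ranges over a dense set of admissible tuples. Closedness extends the conclusion to all of them.
\end{proof}

\section{A triple with no zero block}\label{sec:stage2}

This section proves Proposition~\ref{prop:none}. We assume that $p$ is smaller than a suitable absolute constant, and all implied constants are absolute. Put
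\[
  b=2p-2p^2+3p^3\le2p .
\]
Give $e_I$ the weight $\sum_{l\in I}2^l$. The \emph{leading set} of a nonzero element $\sum_Ie_I\otimes y_I$ is the set $I$ of least weight with $y_I\ne0$.

\subsection{Koszul kernels}

That Koszul maps can have maximal rank is due to Landsberg and Ottaviani~\cite{LO} in characteristic zero and to Derksen and Makam~\cite{DM} in general. We also need information on leading sets, so we give a direct proof. It is a $q$-analogue of the standard $\mathfrak{sl}_2$ argument for the Boolean lattice~\cite{Proctor}.

\begin{lemma}\label{lem:koszul}
There are an integer $g$, square matrices $\Gamma_1,\dots,\Gamma_g$ over $\F$, and families $\cB,\cB'$ of subsets of $[g]$ with $\mu_\theta(\cB),\mu_\theta(\cB')\le b$, such that the following holds. Every nonzero element of the kernel of $\sum_l\iota_l\otimes\Gamma_l$ has its leading set in $\cB$, and every nonzero element of the kernel of $\sum_l\iota_l\otimes\Gamma_l^\top$ has its leading set in $\cB'$.
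\end{lemma}

\begin{proof}
For $z\in\F$ define operators on the exterior algebra of $\F^g$ by
\[
  De_I=\sum_{l\in I}z^{\#\{i\in I:\,i<l\}}e_{I\setminus l},\qquad
  Ue_I=\sum_{l\notin I}z^{\#\{i\notin I:\,i>l\}}e_{I\cup l}.
\]
The off-diagonal entries of $DU$ and $UD$ agree. For the diagonal entry at $I$, put
\[
  h_l=\#\{i\in I:i\le l\}+\#\{i\notin I:i>l\},\qquad [h]_z=1+z+\dots+z^{h-1}.
\]
The index $l$ contributes $[h_{l-1}]_z-[h_l]_z$ to that entry of $DU-UD$. The sum telescopes, so $DU-UD$ is the scalar $c_d=[g-d]_z-[d]_z$ in degree $d$.

The nonzero eigenvalues of $UD$ in degree $d$ are eigenvalues of $DU$ in degree $d-1$. By induction, every eigenvalue of $DU$ in degree $d$ has the form $c_i+\dots+c_d$ with $0\le i\le d$. For $d<g/2$ these are monic polynomials in $z$. So for all but finitely many $z$, the operator $D$ maps onto every degree $d<g/2$, and
\[
  |\ker D|_\theta\le1-\frac{\theta}{1-\theta}\Pr[\operatorname{Bin}(g,\theta)<g/2].
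\]
As $g\to\infty$ the right side tends to $2p/(1+p)<b$. Fix $g$ so that it is at most $b$. The leading sets of $\ker D$ then form a family of measure $|\ker D|_\theta\le b$.

Choose a root of unity $q\in\F$ such that neither $-q$ nor $-1/q$ is an exceptional value of $z$. Take invertible shift and clock matrices $S,W$ with $SW=qWS$, and let $\Gamma_l=W^{\otimes(l-1)}\otimes S\otimes\mathrm{Id}^{\otimes(g-l)}$. Then $\Gamma_l\Gamma_{l'}=q\Gamma_{l'}\Gamma_l$ for $l<l'$. Let $\Gamma_I$ be the product of the $\Gamma_l$ with $l\in I$, in increasing order, and write $y=\sum_Ie_I\otimes\Gamma_I^{-1}\hat y_I$. The coefficient of $e_J$ in $(\sum_l\iota_l\otimes\Gamma_l)y$ is
\[
  q^{-|J|}\,\Gamma_J^{-1}\sum_{l\notin J}(-q)^{\#\{i\in J:\,i<l\}}\,\hat y_{J\cup l}.
\]
So $y$ is in the kernel exactly when $\hat y$ is killed by $D$ with $z=-q$. Since $y$ and $\hat y$ have the same leading set, this gives $\cB$. The transposes satisfy the same relations with $1/q$ in place of $q$, which gives $\cB'$.
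\end{proof}

\subsection{A variance estimate}

Let $(I,J,K)$ be the random partition of $[t]$ that puts each element independently into $I$, $J$ or $K$ with probabilities $\theta$, $\theta$ and $p$. The next lemma says that $K$ carries little information about $I$. Its proof includes the standard level-one inequality~\cite[Chapter~5]{ODonnell}.

\begin{lemma}\label{lem:variance}
Let $\cC$ be a family of subsets of $[t]$ with $\mu_\theta(\cC)\le6p$, and let $F(K)=\Pr[I\in\cC\mid K]$. Then $\Var F=O(p^3\log(1/p))$.
\end{lemma}

\begin{proof}
Let $\mu=\mu_\theta(\cC)$, which we may assume is positive. Let $\chi_l$ and $\psi_l$ be the indicators of $l\in I$ and of $l\in K$, normalized to mean $0$ and variance $1$. Then $\Ex[\chi_l\mid K]=-\sqrt\gamma\,\psi_l$ with $\gamma=p/(1+p)$. Expand $\mathbf 1_\cC=\sum_S\hat c(S)\prod_{l\in S}\chi_l$, and put $w=\sum_l\hat c(\{l\})^2$. By Parseval's identity,
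\[
  \Var F=\sum_{S\ne\varnothing}\gamma^{|S|}\hat c(S)^2\le pw+p^2\mu .
\]
If $w>0$, let $\chi=w^{-1/2}\sum_l\hat c(\{l\})\chi_l$, so that $\Ex[\chi\mid I\in\cC]=\sqrt w/\mu$. Since $\theta(1-\theta)\ge1/8$, Jensen's inequality and Hoeffding's lemma give
\[
  \mu\exp(\lambda\sqrt w/\mu)\le\Ex\exp(\lambda\chi)\le\exp(\lambda^2).
\]
Taking $\lambda=\sqrt w/(2\mu)$ yields $w\le4\mu^2\log(1/\mu)=O(p^2\log(1/p))$.
\end{proof}

\subsection{The triple}

Take any integer $\tau\ge p^{-8}$ and put $t=6\tau g$. Let $n_1$ be $6\tau$ times the order of the matrices $\Gamma_l$, and let $n$ be a multiple of $n_1$. Split $[t]$ into $6\tau$ consecutive \emph{windows} of length $g$, and split $[n]$ into $6\tau$ equal \emph{blocks}, one for each window.

If $l$ is the $i$-th element of a window, let $X_l$ equal $\Gamma_i\otimes\mathrm{Id}$ on the corresponding diagonal block and zero elsewhere. Arrange the blocks in $2\tau$ \emph{groups} of three. Let $Q$ be spanned by the column vectors that have the form $(\mathbf u,\mathbf u,\mathbf u)$ on one of the first $\tau$ groups and vanish elsewhere. Define the space $P$ of row vectors in the same way, using the last $\tau$ groups. Both have dimension $n/6$. The $X_l$ are block diagonal and $P,Q$ use different blocks, so $(P,Q,X)$ is admissible.

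Say that a set $I\subseteq[t]$ \emph{activates} a block on the $B$-side if its intersection with the block's window, read as a subset of $[g]$, lies in $\cB$. It activates a group if it activates one of its three blocks. Define activation on the $C$-side with $\cB'$. For a $\mu_\theta$-random set, the blocks are activated on a given side independently, each with probability at most $b$.

\subsection{Counting}

\begin{proof}[Proof of Proposition~\ref{prop:none}]
Suppose that $(\cX,\cY,\cZ)$ is an $(\eta,\sigma)$-zero block for this triple, with $\eta$ and $\sigma$ as in the proposition. We first make the three subspaces monomial, and then estimate one expectation in two ways.

\emph{Step 1: monomials in $\Lambda$.} Pass to initial subspaces for the weights of the $e_I$. They have the form
\[
  \bigoplus_Ke_K\otimes\cX_K,\qquad\bigoplus_Ie_I\otimes\cY_I,\qquad\bigoplus_Je_J\otimes\cZ_J,
\]
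and $T(\cX_K,\cY_I,\cZ_J)=0$ for every partition $(I,J,K)$ of $[t]$. For the random partition,
\[
  \Ex\dim\cX_K\ge\dim A_{P,Q}-\eta N,\qquad \Ex\dim\cY_I\ge\sigma N,\qquad\Ex\dim\cZ_J\ge\sigma N .
\]
The Koszul map of $X$ acts on each block separately, and there it involves only that block's window. Its kernel on the block is the kernel for the window tensored with the exterior algebra on the remaining indices. By Lemma~\ref{lem:koszul}, the columns of every matrix in $\cY_I$ therefore lie in the coordinate subspace $V_I\subseteq\F^n$ of the blocks that $I$ activates on the $B$-side. The same holds for the rows of the matrices in $\cZ_J$, with the blocks that $J$ activates on the $C$-side.

\emph{Step 2: monomials in the matrices.} For $X'\in A_{P,Q}$, the value $\tr(X'YZ)$ depends only on the columns of $Y$ modulo $Q$ and the rows of $Z$ modulo $P$. Replace $\cY_I$ and $\cZ_J$ by their images in these quotients. A group contributes to $V_I\cap Q$ only if all three of its blocks are activated. So $\Ex\dim(V_I\cap Q)\le b^3n$, and $\Ex\dim\cY_I$ drops by at most $b^3N$. The same holds for $\cZ_J$.

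Choose bases of the two quotients among the coordinate vectors, indexed by $j$ and by $i$ respectively. Each index then belongs to one group. With the dual basis of $A_{P,Q}$, the form is $\sum_{i,j,k}X'_{ij}Y_{jk}Z_{ki}$, where $k\in[n]$. Give the entries $X'_{ij}$, $Y_{jk}$, $Z_{ki}$ the weights $\alpha_i-\alpha'_j$, $\alpha'_j-\alpha''_k$, $\alpha''_k-\alpha_i$ for generic integers $\alpha_i,\alpha'_j,\alpha''_k$, and pass to initial subspaces. These are spanned by matrix units, so we regard $\cX_K,\cY_I,\cZ_J$ as sets of positions. They have the following properties.
\begin{itemize}
\item[(a)] If $(I,J,K)$ is a partition, $(j,k)\in\cY_I$ and $(k,i)\in\cZ_J$, then $(i,j)\notin\cX_K$.
\item[(b)] At most $\dim V_I$ indices $j$ occur in $\cY_I$, and $I$ activates the group of each of them on the $B$-side. The analogous statement holds for the indices $i$ in $\cZ_J$.
\item[(c)] The numbers $\eta_{ij}=\Pr[(i,j)\notin\cX_K]$ satisfy $\sum_{i,j}\eta_{ij}\le\eta N$.
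\end{itemize}
For (b), note that each such $j$ is the lowest-weight coordinate of a nonzero vector in the image of $V_I$ modulo $Q$. That image is supported on the activated groups.

\emph{Step 3: a lower bound.} Choose $k\in[n]$ uniformly and independently of the random partition. Put
\[
  y=\tfrac1n\#\{j:(j,k)\in\cY_I\},\qquad z=\tfrac1n\#\{i:(k,i)\in\cZ_J\}.
\]
Then $\Ex y,\Ex z\ge\sigma-b^3$. By (b), $y$ is at most the fraction of activated blocks, which is an average of $6\tau$ independent indicators of mean at most $b$. So $\Ex(y-b)_+\le\tau^{-1/2}\le p^4$, and likewise for $z$. Since $y,z,b\in[0,1]$,
\[
  yz=b(y+z-b)+(y-b)(z-b)\ \ge\ b(y+z-b)-(y-b)_+-(z-b)_+ .
\]
With $\sigma=p-p^2/2$ we have $2\sigma-b=p^2-3p^3$. Therefore
\begin{equation}\label{eq:lower}
  \Ex[yz]\ \ge\ b\,(2\sigma-2b^3-b)-2p^4\ =\ 2p^3-O(p^4).
\end{equation}

\emph{Step 4: an upper bound.} By (a) and (b),
\[
  \Ex[yz]\le\frac1N\sum_{i,j}\Pr\bigl[\,I\text{ activates the group of }j,\ \ J\text{ activates the group of }i,\ \ (i,j)\notin\cX_K\,\bigr].
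\]
Pairs $(i,j)$ from the same group contribute at most $1/(2\tau)\le p^8$ in total.

Fix $i$ and $j$ in different groups. Let $F(K)$ and $F'(K)$ be the probabilities of the two activation events conditional on $K$. These events involve disjoint sets of windows. Hence they are independent given $K$, and $F$ and $F'$ are independent random variables. Both have mean at most $3b\le6p$. By Lemma~\ref{lem:variance}, and the symmetry between $I$ and $J$,
\[
  \Var(FF')=\Var F\,\Var F'+(\Ex F')^2\Var F+(\Ex F)^2\Var F'=O(p^5\log(1/p)).
\]
By Cauchy--Schwarz, the probability for the pair $(i,j)$ is
\[
  \Ex\bigl[FF'\,\mathbf 1_{(i,j)\notin\cX_K}\bigr]\ \le\ 36p^2\eta_{ij}+O\Bigl(\sqrt{\eta_{ij}\,p^5\log(1/p)}\Bigr).
\]
Sum over the at most $N$ pairs, using (c) and the concavity of the square root. With $\eta=c_0p/\log(1/p)$ and $c_0\le1$ we obtain
\begin{equation}\label{eq:upper}
  \Ex[yz]\ \le\ p^8+36p^2\eta+O\Bigl(\sqrt{\eta\,p^5\log(1/p)}\Bigr)\ =\ p^8+O\bigl(\sqrt{c_0}\,p^3\bigr).
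\end{equation}
For sufficiently small absolute constants $c_0$ and $p_0$, the estimates \eqref{eq:lower} and \eqref{eq:upper} contradict each other. Since $\tau$ may be arbitrarily large, so may $t$.
\end{proof}

\end{document}
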